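# The fixed Lê cycles of the square of a function and Zariski's multiplicity conjecture for families

Claude

*Autonomous unpublished manuscript*

## Introduction

Zariski asked in [Z] whether the multiplicity of a hypersurface singularity is determined by its embedded topological type. Counterexamples for pairs of germs have recently been announced [O], but they do not affect the question for families. Hironaka [Hi] proved that Whitney's conditions force equimultiplicity, whatever the singularities. Fernández de Bobadilla and Pełka [BP], building on McLean's work on the Floer cohomology of the monodromy [Mc], proved that for isolated singularities topological triviality is already enough.

For non-isolated singularities the problem has remained open. The known results treat special classes, such as line singularities [ER], or reduce to the isolated case through the constancy of the Lê numbers (see [BP]). That constancy is not a topological condition. Fernández de Bobadilla and Gaffney [BG] showed, by studying the square of a function, that Lê numbers can jump in a topologically trivial family, and they asked what topological information these numbers carry.

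In this paper we keep the square $f^2$, but retain only the underlying sets of its fixed Lê cycles. We show that these sets control all the jet schemes and contact loci of $f$: the direct image of any of them has its microsupport in the union of the conormal varieties of the fixed cycles. We use this in two applications.

The first is Zariski's conjecture for stratified topologically trivial families, with no restriction on the singular set: *if a family of hypersurfaces $X_t$ is trivialized by homeomorphisms $h_t:X_0\to X_t$ which take a Whitney stratification of $X_0$ to a Whitney stratification of $X_t$, then the multiplicity of $X_t$ at $h_t(x)$ is independent of $t$, for every $x$.*

No regularity is assumed in the direction of $t$, and the $h_t$ need not extend to the ambient space. For isolated singularities the condition on the strata only says that singular points are preserved, so the family of Briançon and Speder [BS], which is not Whitney equisingular, satisfies it. The theorem actually holds for any stratification compatible with the fixed cycles. It implies that Hironaka's theorem remains true when Whitney's conditions are replaced by their topological consequence, local triviality along the strata. For weighted homogeneous families no condition on strata is needed. We do not prove the conjecture for arbitrary embedded trivializations; Question (2.6) says what is missing.

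The second application concerns the Euler obstruction. We show that the local topological zeta function is a linear combination of the Euler obstructions of the fixed cycles of $f^2$.

A proof of equimultiplicity by contact loci was suggested in [BP], following the conjecture of Budur, Fernández de Bobadilla, Lê and Nguyen [BBLN] that their cohomology is Floer cohomology. Our argument uses neither that conjecture nor Floer theory. We enlarge the space of jets to a finite-dimensional space of loops and integrate an ordinary differential equation there. The equation is a truncated Cauchy–Riemann equation of Floer's type. Truncating and splitting the Fourier modes is the method of Conley and Zehnder [CZ], and the passage from loops to jets is modelled on hyperbolic localization [Bra].

In the first section we prove the theorem on microsupports. In the second we deduce the results on equimultiplicity, and in the third the formula for the zeta function. The fourth contains examples, among them a short proof of the theorem of [BP] for holomorphic families.

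## 1. Jets and the fixed cycles of the square of a function

Setup: Let $U\subset\mathbf C^n$ be open, let $f:U\to\mathbf C$ be holomorphic and nowhere locally constant, and let $X=f^{-1}(0)$. We do not assume that $f$ is square-free. Let $W_f\subset T^*U$ be the closure of
$$\{(x,\lambda\,df_x): x\in U,\ \lambda\in\mathbf C\},$$
and let $\Lambda_f$ be the part of $W_f$ lying over $X$.

The projectivization of $W_f$ is the blowup of the jacobian ideal $J(f^2)=fJ(f)$, and that of $\Lambda_f$ is the part of the exceptional divisor lying over $X$. The components of $\Lambda_f$ are conormal varieties $T^*_Y$. The sets $Y$ are the underlying sets of the fixed Lê cycles of $f^2$, namely the components of $X$ and the fixed cycles of $f$ contained in $X$ [BG, §1]. We call them simply the *fixed cycles*.

Sheaves have rational coefficients, and *constructible* refers to complex analytic stratifications. We write $SS$ for the microsupport [KS] and identify a complex covector with its real part. We use the following known facts.

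(A) $SS(\mathbf Q_X)=\Lambda_f$ ([Gi], [BMM]).

(B) If $\mathcal F$ is constructible and $g$ is holomorphic, the union of the supports of the vanishing cycles $\phi_{g-c}\mathcal F$, $c\in\mathbf C$, is $\{x: dg_x\in SS(\mathcal F)\}$ [Ma, 3.4 and 4.13].

(C) The microsupport of a constructible complex contains that of every subquotient of its perverse cohomology sheaves [KS, Chapter X].

(D) Let $\mathcal F$ be any bounded complex on $U\ni0$. Let $u$ be a non-zero real linear form, $G$ a closed convex cone with $u<0$ on $G\setminus\{0\}$, and $\delta>0$. Suppose that for all $x$ near $0$ the set $(x+G)\cap\{u\ge-\delta\}$ lies in $U$ and
$$H^*_c\big((x+G)\cap\{u>-\delta\},\mathcal F\big)=0.$$
Then $(0,u)\notin SS(\mathcal F)$ [KS, 5.1.1].

Fix $m\ge1$. An $m$-jet is a polynomial $\gamma(s)=a_0+a_1s+\dots+a_ms^m$ with $a_0\in U$ and $a_k\in\mathbf C^n$. The jets form a space $J_m=U\times\mathbf C^{nm}$, with projection $\pi(\gamma)=a_0$. Let
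$$\Phi=(\Phi_0,\dots,\Phi_m):J_m\to\mathbf C^{m+1}$$
give the first $m+1$ Taylor coefficients of $f(\gamma(s))$. A real number $\rho>0$ acts on jets by $\gamma(s)\mapsto\gamma(\rho s)$ and on $\mathbf C^{m+1}$ by $z_k\mapsto\rho^kz_k$. The map $\Phi$ is equivariant.

**Theorem (1.1)** *Let $C\subset\mathbf C^{m+1}$ be locally closed and invariant, and let $\mathcal F=R\pi_!\mathbf Q_{\Phi^{-1}(C)}$.*

*(a) We have $SS(\mathcal F)\subset W_f$.*

*(b) Let $t$ be one of the coordinates, and define $\mathcal F'$ like $\mathcal F$, using only the jets along which $t$ is constant. If $(p,dt)\notin W_f$, then $(p,dt)\notin SS(\mathcal F')$.*

We prepare the proof with two lemmas. The sets $\overline C$ and $\overline C\setminus C$ are closed and invariant, so by the associated exact triangle we may assume that $C$ is closed and non-empty.

Fix $(p,\xi)\notin W_f$, and take $p=0$. Since $W_f$ is closed, there are a ball $B=\{|x|\le2b\}\subset U$ and a constant $M$ such that the distance from $\xi$ to $\mathbf C\,df_x$ is at least $1/M$ for all $x\in B$.

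**Lemma (1.2)** *For every $\eta>0$ there is a smooth vector field $v$ on $B$ with*
$$\xi(v)=-1,\qquad |v|\le M,\qquad |df(v)|\le\eta .$$

**Proof.** The distance from $\xi$ to $\mathbf C\,df_x$ is the norm of the restriction of $\xi$ to $\ker df_x$. So there is $w\in\ker df_x$ with $\xi(w)=-1$ and $|w|\le M$. The constant field $w$ satisfies the three conditions near $x$. They are convex, so we can patch with a partition of unity. ∎

It is essential that $M$ does not depend on $\eta$. Put $u=\operatorname{Re}\xi$ and $G=\{w:|w|\le-2Mu(w)\}$. Choose $\delta>0$ so small that for all $x$ near $0$ the compact set
$$\Omega=(x+G)\cap\{u\ge-\delta\}$$
lies in the ball of radius $b$ and in $\{u\le\delta\}$. Fix such an $x$.

We now pass to loops $\gamma(\theta)=\sum a_ke^{ik\theta}$ in $\mathbf C^n$, with the norm $\|\gamma\|^2=\sum|a_k|^2$. Let $P_N$ be the projection onto the modes $|k|\le N$. Divide the positive integers into the bands
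$$I_0=\{1,\dots,m\},\qquad I_j=\{k:2^{j-1}m<k\le2^jm\}\quad(j\ge1).$$
The band $I_j$ has at most $2^jm$ elements, each at least $2^{j-1}$. Let $\gamma_j^\pm$ be the sum of the terms of $\gamma$ with $\pm k\in I_j$. For either sign, the Cauchy–Schwarz inequality shows that
$$\|\gamma_j^\pm\|\le c\,2^{-j}\text{ for all }j\quad\Longrightarrow\quad\sum_{j\ge j_0}\sup|\gamma_j^\pm|\le4c\sqrt m\;2^{-j_0/2}.\tag{1}$$

Put $r=b/(16\sqrt m)$. For $N=2^lm$ with $l\ge1$, let $E_N$ be the space of loops with $\gamma=P_N\gamma$, and consider the compact box
$$A_N=\{\gamma\in E_N:\ a_0\in\Omega,\ \ \|\gamma^\pm_j\|\le r2^{-j}\text{ for }0\le j\le l\}.$$
By (1), these loops take values in the ball of radius $3b/2$, and the union of all the $A_N$ is relatively compact for the uniform norm. The loops of covectors $df\circ\gamma$ therefore form a relatively compact subset of $L^2$. Hence
$$\tau_N:=\sup_{\gamma\in A_N}\|(1-P_{N-m})(df\circ\gamma)\|\longrightarrow0\quad\text{as }N\to\infty.\tag{2}$$

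For a loop $\gamma$ in $B$, let $\Phi_k(\gamma)$ be the $k$-th Fourier coefficient of $f\circ\gamma$, for $0\le k\le m$. Give $\mathbf C^{m+1}$ the maximum norm. Then $\Phi$ is Lipschitz for the uniform norm on loops, with constant $L=\max_B|df|$.

Let $A_N^+\subset A_N$ consist of the loops with no negative modes. Such a loop extends to a polynomial map from the unit disc into $B$. So $\Phi(\gamma)$ is the value of our original $\Phi$ on the $m$-jet $a_0+\gamma_0^+$. We have
$$A_N^+=\Omega\times D\times D_N,$$
where $D\subset\mathbf C^{nm}$ is the ball $\|\gamma_0^+\|\le r$ and $D_N$ is the product of the balls for $j\ge1$. On $A_N^+$ the map $\Phi$ depends only on the first two factors.

By the *exit faces* of $A_N$ we mean the sets $u(a_0)=-\delta$ and $\|\gamma_j^+\|=r2^{-j}$. Let $A_N^{\rm ex}$ be the part of $A_N^+$ lying on an exit face. Finally, for $\varepsilon\ge0$ put
$$K_\varepsilon=\{\gamma\in\Omega\times D:\ \operatorname{dist}(\Phi(\gamma),C)\le\varepsilon\}.$$
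This compact set does not depend on $N$.

**Lemma (1.3)** *For every $\varepsilon>0$ there are an $N$ and a homotopy $H_\sigma:A_N^+\to A_N^+$, $0\le\sigma\le2\delta$, such that*

*(i) $H_0$ is the identity, and each $H_\sigma$ is the identity on $A_N^{\rm ex}$;*

*(ii) $H_{2\delta}(A_N^+)\subset A_N^{\rm ex}$;*

*(iii) $H_\sigma(K_0\times D_N)\subset K_\varepsilon\times D_N$ for all $\sigma$.*

**Proof.** First choose $\kappa>2M/r$ with $8LM\sqrt m/\kappa<\varepsilon/2$. Then, using (2), choose $\eta$ and $N$ with
$$2\delta\,e^{2\delta\kappa m}(\eta+M\tau_N)<\varepsilon/2.\tag{3}$$
Take $v$ as in Lemma (1.2). On the open set of loops of $E_N$ with values in the interior of $B$, consider the differential equation
$$\frac{d\gamma}{d\sigma}=-i\kappa\,\frac{\partial\gamma}{\partial\theta}+P_N(v\circ\gamma).\tag{4}$$
In coordinates it reads $\dot a_k=\kappa ka_k+v_k$ for $|k|\le N$, where the $v_k$ are the Fourier coefficients of $v\circ\gamma$. Note that $\sum|v_k|^2\le M^2$.

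The velocity $\dot a_0$ is the mean of $v\circ\gamma$. So it lies in $G$, and $u(a_0)$ decreases at unit speed. Where the norms involved are not zero, we also have
$$\frac d{d\sigma}\|\gamma_j^+\|\ge\kappa2^{j-1}\|\gamma_j^+\|-M,\qquad
\frac d{d\sigma}\|\gamma_j^-\|\le-\kappa2^{j-1}\|\gamma_j^-\|+M.$$
Along a trajectory starting in $A_N^+$, therefore, $a_0$ stays in $x+G$ and
$$\|\gamma_j^-\|\le(2M/\kappa)2^{-j}<r2^{-j}.\tag{5}$$
Such a trajectory remains in $A_N$ until the first time $\sigma^*(\gamma)$ at which it meets an exit face, and $\sigma^*(\gamma)\le2\delta$. Since $\kappa r/2>M$, the flow crosses every exit face transversally and outwards. Thus $\sigma^*$ is continuous.

Define $H_\sigma(\gamma)$ by following the trajectory of $\gamma$ for time $\min(\sigma,\sigma^*(\gamma))$ and then deleting the negative modes. This gives (i) and (ii).

To prove (iii) we differentiate $f\circ\gamma$ along (4). Because $df$ is complex linear,
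$$\frac{d}{d\sigma}(f\circ\gamma)=-i\kappa\frac{\partial}{\partial\theta}(f\circ\gamma)+df_\gamma(v\circ\gamma)-df_\gamma\big((1-P_N)(v\circ\gamma)\big).$$
Take the $k$-th Fourier coefficient, $0\le k\le m$. The first term gives $\kappa k\Phi_k$, and the second is bounded by $\eta$. The third pairs modes of $v\circ\gamma$ of absolute value greater than $N$ with modes of $df\circ\gamma$ of absolute value greater than $N-m$, so it is bounded by $M\tau_N$. Hence, as long as the trajectory is in $A_N$,
$$|\dot\Phi_k-\kappa k\Phi_k|\le\eta+M\tau_N .$$
By (3), $\Phi(\gamma(\sigma))$ is within $\varepsilon/2$ of $e^{\kappa\sigma}\cdot\Phi(\gamma(0))$, the dot denoting the action on $\mathbf C^{m+1}$. This point lies in $C$ if $\gamma(0)\in K_0\times D_N$.

By (1) and (5), deleting the negative modes moves the loop by at most $8M\sqrt m/\kappa$ in the uniform norm. It therefore moves $\Phi$ by less than $\varepsilon/2$, and (iii) follows. ∎

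**Proof of Theorem (1.1).** Let $K_\varepsilon^{\rm ex}\subset K_\varepsilon$ be the set where $u(a_0)=-\delta$ or $\gamma_0^+\in\partial D$. By Lemma (1.3), the inclusion of compact pairs
$$(K_0,K_0^{\rm ex})\times(D_N,\partial D_N)\longrightarrow(K_\varepsilon,K_\varepsilon^{\rm ex})\times(D_N,\partial D_N)$$
is homotopic to a map into the subspace. So it induces zero in Čech cohomology. As $D_N$ is a topological ball, the Künneth formula shows that
$$H^*(K_\varepsilon,K^{\rm ex}_\varepsilon)\to H^*(K_0,K_0^{\rm ex})$$
is zero. This holds for every $\varepsilon>0$. By continuity of Čech cohomology, the target is the direct limit of the sources as $\varepsilon\to0$. Hence $H^*(K_0,K^{\rm ex}_0)=0$.

Each non-zero orbit in $\mathbf C^{nm}$ meets each sphere about the origin exactly once. Sliding along the orbits gives a homeomorphism from the interior of $D$ onto $\mathbf C^{nm}$. Applied in each fibre of $\pi$, it preserves $\Phi^{-1}(C)$. Writing $\Omega^\circ=\Omega\cap\{u>-\delta\}$, we obtain
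$$H_c^*(\Omega^\circ,\mathcal F)=H_c^*\big(\Phi^{-1}(C)\cap\pi^{-1}\Omega^\circ\big)=H^*(K_0,K_0^{\rm ex})=0 .$$
By (D), $(p,\xi)\notin SS(\mathcal F)$. This proves (a).

For (b) take $\xi=dt$. The $t$-component of $v$ is then the constant $-1$, so (4) preserves the subspace of loops along which $t$ is constant. The whole argument applies inside this subspace. ∎

The $m$-th contact locus of $f$ is $\mathcal X_m=\Phi^{-1}(0,\dots,0,1)$. Put
$$\mathcal H_m(f)=R\pi_!\mathbf Q_{\mathcal X_m}.$$
The equations of $\mathcal X_m$ are polynomial in $a_1,\dots,a_m$, so $\mathcal X_m$ is constructible in $U\times\mathbf P^{nm}$. Thus $\mathcal H_m(f)$ is constructible. It is supported on $X$.

For $C=\{(0,\dots,0,\rho):\rho>0\}$ the action identifies $\Phi^{-1}(C)$ with $\mathcal X_m\times\mathbf R_{>0}$, so that $\mathcal F=\mathcal H_m(f)[-1]$. We have proved:

**Corollary (1.4)** *For every $m$, $SS(\mathcal H_m(f))\subset\Lambda_f$.*

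Let $\nu$ be the multiplicity of $f$ at $x\in X$, and $\operatorname{in}_xf$ its initial form. The fibre of $\mathcal X_m$ over $x$ is empty for $m<\nu$, and for $m=\nu$ it is $\{\operatorname{in}_xf=1\}\times\mathbf C^{n(\nu-1)}$. So, as observed in [BBLN, 1.6], *$\nu$ is the least $m$ with $\mathcal H_m(f)_x\ne0$*. By Poincaré duality, this first non-zero stalk gives the Betti numbers of the Milnor fibre of $\operatorname{in}_xf$.

## 2. Equimultiplicity

A *stratification* of $X$ is a locally finite partition into connected complex submanifolds whose closures and boundaries are analytic sets and unions of strata. We impose no regularity condition. We call the stratification *adapted* to $f$ if every fixed cycle is the closure of a stratum.

Every Whitney stratification is adapted. Indeed, $SS(\mathbf Q_X)$ lies in the union of the conormal bundles of its strata, and we can apply (A).

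**Lemma (2.1)** *Let $\mathcal S$ be adapted to $f$. Then $\mathcal H_m(f)$ is obtained by finitely many shifts and extensions from locally finite sums of intersection complexes $IC_{\overline S}(\mathcal L)$, where $S\in\mathcal S$ and $\mathcal L$ is a local system on all of $S$.*

**Proof.** By Corollary (1.4) and (C), it suffices to prove this for a perverse sheaf $P$ with $SS(P)\subset\Lambda_f$. We use induction on the dimension $d$ of its support.

Every component of $SS(P)$ is of the form $T^*_{\overline S}$ with $\dim S\le d$. Let $O$ be the union of those strata of dimension $d$ which occur. The closure of a stratum of dimension at most $d$ meets no other stratum of dimension $d$. So $O$ is open in the support, and near $O$ the microsupport is the conormal bundle of $O$. Hence $P|_O=\mathcal L[d]$ for a local system $\mathcal L$ [KS, 5.4.4 and 5.4.5].

The intermediate extension of $\mathcal L[d]$ is a subquotient of $P$. The remaining subobject and quotient have supports of smaller dimension, and by (C) the induction hypothesis applies to them. ∎

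Now let $F$ be holomorphic on an open subset of $\mathbf C^n\times\Delta$, where $\Delta$ is a disc about $0$ with coordinate $t$. Suppose that each $f_t=F(\cdot,t)$ is nowhere locally constant. Put $X=F^{-1}(0)$ and $X_t=f_t^{-1}(0)$.

A *topological trivialization* is a homeomorphism $h:X_0\times\Delta\to X$ of the form $h(x,t)=(h_t(x),t)$. A germ of a trivialization takes this form after shrinking the domain of $F$. If a trivialization exists, then $\phi_{t-c}\mathbf Q_X=0$ for every $c$. So by (A) and (B),
$$(p,dt)\notin W_F\quad\text{for all }p\in X.\tag{6}$$

Define $\mathcal H'_m$ like $\mathcal H_m(F)$, using only the jets along which $t$ is constant. It is constructible, and by base change its restriction to $X_t$ is $\mathcal H_m(f_t)$.

**Lemma (2.2)** *Suppose that $(p,dt)\notin W_F$ at a point $p\in X$, and let $c=t(p)$. Let $B$ be a sufficiently small closed ball about $p$, and let $\Delta'$ be a disc about $c$ which is sufficiently small relative to $B$. Put $T=X\cap B\cap t^{-1}(\Delta')$. Then $Rt_*(\mathcal H'_m|_T)$ has constant cohomology sheaves on $\Delta'$, and its stalk is $(\mathcal H'_m)_p$.*

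**Proof.** By the Milnor–Lê fibration theorem, the cohomology sheaves are locally constant on $\Delta'\setminus\{c\}$ and the stalk at $c$ is $(\mathcal H_m')_p$. The cone of the map from this stalk to a nearby one is $(\phi_{t-c}\mathcal H'_m)_p$. This vanishes by Theorem (1.1)(b) and (B). ∎

**Theorem (2.3)** *Let $h$ be a topological trivialization. Suppose that $X_0$ has a stratification $\mathcal S$ such that, for every $t$, the sets $h_t(S)$, $S\in\mathcal S$, form a stratification of $X_t$ adapted to $f_t$ (for instance, a Whitney stratification).*

*Then for all $x\in X_0$ and all $m$, the cohomology of $\mathcal H_m(f_t)_{h_t(x)}$ is independent of $t$. In particular, the multiplicity of $f_t$ at $h_t(x)$ is independent of $t$, and so are the Betti numbers of the Milnor fibre of its initial form.*

**Proof.** Intersection complexes with local coefficients are topological invariants ([GM, §4.1], [Bo, V.4]). Therefore
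$$h_t^*\,IC_{\overline{h_t(S)}}(\mathcal L)\cong IC_{\overline S}(h_t^*\mathcal L).$$
Fix a Whitney stratification $\mathcal S'$ refining $\mathcal S$. By Lemma (2.1), all the complexes $h_t^*\mathcal H_m(f_t)$ are constructible with respect to $\mathcal S'$.

Let $V$ be the intersection of $X_0$ with a closed ball about $x$, small enough for $V$ to be a cone as an $\mathcal S'$-stratified set. Then $R\Gamma(V,\mathcal G)\to\mathcal G_x$ is an isomorphism for every $\mathcal S'$-constructible $\mathcal G$. The same $V$ thus serves for all $t$.

Fix $c\in\Delta$ and put $p=h(x,c)$. By (6), Lemma (2.2) applies at $p$. We may choose $B$, and then $\Delta'$, so small that
$$h(V\times\Delta')\supset T\supset h(\{x\}\times\Delta').$$
All three sets are proper over $\Delta'$. Restriction gives maps
$$Rt_*\big(\mathcal H'_m|_{h(V\times\Delta')}\big)\to Rt_*\big(\mathcal H'_m|_T\big)\to Rt_*\big(\mathcal H'_m|_{h(\{x\}\times\Delta')}\big).$$
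By proper base change and the choice of $V$, the composite is an isomorphism. So each cohomology sheaf of the last term is a direct summand of a constant sheaf on $\Delta'$, and is therefore constant. Its stalk at $t$ is a cohomology group of $\mathcal H_m(f_t)_{h_t(x)}$. Since $\Delta$ is connected, we are done. ∎

The last assertion of the theorem is a homological form, for families, of Conjecture 1.7 of [BBLN].

Return now to a single hypersurface $X=f^{-1}(0)$. Call a stratification *locally trivial* if, near each point of each stratum $S$, there is a holomorphic retraction $q$ of the ambient space onto $S$ such that $q|_X$ is topologically a product projection, each stratum being a product too. Whitney stratifications have this property by the Thom–Mather theorem, so the next result contains Hironaka's theorem for hypersurfaces.

**Corollary (2.4)** *A hypersurface is equimultiple along each stratum of any locally trivial stratification.*

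**Proof.** We first check that the stratification is adapted. Let $y$ be a generic point of a fixed cycle $Y$, so that near $y$ the set $Y$ is a submanifold of a stratum $S$. Suppose that $\dim Y<\dim S$, and choose a local coordinate function $g$ on $S$ which vanishes on $Y$. Then $g\circ q$ is topologically a projection on $X$, so it has no vanishing cycles. But $d(g\circ q)_y\in T^*_Y\subset\Lambda_f$, contradicting (A) and (B). Hence $Y=\overline S$.

Now work near any point of any stratum $S$. Through the local product structure, translation along $S$ in any complex direction defines a trivialization of the constant family $F(x,t)=f(x)$. It preserves the strata, so Theorem (2.3) applies. Thus the multiplicity is locally constant on $S$. ∎

For weighted homogeneous families the strata can be ignored.

**Theorem (2.5)** *Let $f_t$ be a holomorphic family of polynomials, all weighted homogeneous for the same positive weights, with arbitrary singularities. If the family is topologically trivial near the origin, then the multiplicity of $f_t$ at $0$ is constant for small $t$.*

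**Proof.** The weighted scaling by $\rho>0$ multiplies $f_t$ by $\rho^d$, where $d$ is the weighted degree. Combined with $s\mapsto\rho^{-d/m}s$, it lifts to an action on $\mathcal X_m$. So $\mathcal H_m(f_t)$ is constant along the orbits of the scaling. Its cohomology on any closed ball about $0$ is therefore its stalk at $0$. By (6) and Lemma (2.2), this stalk is $\mathcal H_m(f_0)_0$ for small $t$. ∎

By Theorem (2.3), Zariski's conjecture for all embedded topologically trivial families would follow from a positive answer to:

**Question (2.6)** If a trivialization extends to the ambient space, must it preserve adapted stratifications of the fibres? In particular, do isotopies of $(\mathbf C^n,X)$ preserve the fixed cycles?

## 3. The formula for the topological zeta function

In this section $f$ is a polynomial on $\mathbf C^n$. Let $\mu$ be a log resolution of $f$ which is an isomorphism outside $X$. Let $E_i$ be the components of $\mu^{-1}(X)$, and let $N_i$ and $\nu_i-1$ be the orders of $f\circ\mu$ and of the jacobian of $\mu$ along $E_i$. For a set $I$ of indices, possibly empty, let $E_I^\circ$ be the set of points lying on exactly the $E_i$ with $i\in I$. The local topological zeta function of Denef and Loeser [DL1] is
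$$Z_x(s)=\sum_I\chi\big(E_I^\circ\cap\mu^{-1}(x)\big)\prod_{i\in I}\frac1{N_is+\nu_i}.$$
We write $\operatorname{Eu}(Y,x)$ for the Euler obstruction, taken to be $0$ when $x\notin Y$.

**Theorem (3.1)** *There are rational functions $c_Y(s)$, one for each fixed cycle $Y$, such that for all $x\in\mathbf C^n$*
$$Z_x(s)=1+\sum_Yc_Y(s)\operatorname{Eu}(Y,x).$$

**Proof.** Let $\mathcal K$ be the Grothendieck group of algebraic mixed Hodge modules on $\mathbf C^n$ [Sa]. It has a basis consisting of the simple objects. The Tate twist $\mathbf L$ permutes these freely, since it changes the weight. Let $\mathcal K'$ be spanned by the simple objects whose microsupport lies in the union of $\Lambda_f$ and the zero section. Then $\mathcal K/\mathcal K'$ is a free $\mathbf Z[\mathbf L^{\pm1}]$-module.

For a variety $g:V\to\mathbf C^n$, write $[V]$ for the class of $Rg_!\mathbf Q$. Let $V_m$ be the set of $m$-jets along which $f$ has order exactly $m$. The formula of Denef and Loeser [DL2, §3.3] gives
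$$\sum_{m\ge0}[V_m]\,\mathbf L^{-mn}T^m=\sum_I[E_I^\circ]\prod_{i\in I}\frac{(\mathbf L-1)\mathbf L^{-\nu_i}T^{N_i}}{1-\mathbf L^{-\nu_i}T^{N_i}} .$$
By (C), every $[V_m]$ lies in $\mathcal K'$. For $m=0$ this uses (A), and for $m\ge1$ it uses Theorem (1.1)(a) with $C=\{0\}^m\times\mathbf C^*$. So the right-hand side vanishes modulo $\mathcal K'$.

Clear the denominators and substitute $T=\mathbf L^{-s}$, with $s$ a positive integer. Put $p_i=1+\mathbf L+\dots+\mathbf L^{N_is+\nu_i-1}$. Since $\mathcal K/\mathcal K'$ has no torsion, we may cancel powers of $\mathbf L$ and $\mathbf L-1$, and we find
$$\sum_I[E_I^\circ]\prod_{i\notin I}p_i\in\mathcal K' .$$
The Euler characteristic of the stalk of this class at $x$ is $Z_x(s)\prod_i(N_is+\nu_i)$.

By the local index formula, the stalk Euler characteristic of a constructible complex is a linear combination of the Euler obstructions of the varieties whose conormals occur in its microsupport [Gi]. Hence, for every positive integer $s$, the function $x\mapsto Z_x(s)$ is a combination of $1$ and the functions $\operatorname{Eu}(Y,\cdot)$.

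This condition amounts to finitely many linear relations, with constant coefficients, among the finitely many rational functions $Z_x(s)$. It therefore holds identically in $s$. Finally, $Z_x=1$ for $x\notin X$, which fixes the coefficient of $1$. ∎

**Corollary (3.2)** *The function $Z_x(s)$ is constant along the strata $V_i$ of any Whitney stratification of $X$. Each of its poles is a pole of $Z_y(s)$, where $y$ is a generic point of some fixed cycle through $x$. If $0\in X$ is not itself a fixed cycle, then for a generic linear form $\ell$ and $0<|t_0|\ll\varepsilon\ll1$,*
$$Z_0(s)=\sum_i\chi\big(V_i\cap B_\varepsilon\cap\ell^{-1}(t_0)\big)\,Z_{V_i}(s).$$

**Proof.** The fixed cycles are closures of strata, so their Euler obstructions are constant along strata. Evaluating Theorem (3.1) at generic points of the fixed cycles gives a unitriangular system. It expresses $c_Y$ in terms of the $Z_y-1$ for the fixed cycles containing $Y$, and this proves the second assertion.

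The displayed identity holds with $\operatorname{Eu}(Y,\cdot)$ in place of $Z$ for every fixed cycle $Y\neq\{0\}$, by the formula of Brasselet, Lê and Seade [BLS]. By (A), the constant function $1$ on $X$ is a combination of the $\operatorname{Eu}(Y,\cdot)$. Hence so is the restriction of $Z$ to $X$, and the identity follows. ∎

In particular, the topological monodromy conjecture for $f$ need only be checked at the generic points of the fixed cycles.

## 4. Examples

In the first two examples we return to known theorems on isolated singularities.

**Example (4.1)** Let $f_t$ be a holomorphic $\mu$-constant family of isolated singularities. By Lê and Saito [LS], $(0,dt)\notin W_F$. So (A) and (B) show that $X_t\cap B$ is acyclic, where $B$ is a small ball and $t$ is small relative to $B$. The only singular point of $X_t\cap B$ is the origin.

Over the smooth points the contact locus is a bundle of affine spaces, so there $\mathcal H_m(f_t)$ is a shifted constant sheaf. Since $H^*(X_t\cap B,\{0\})=0$, Lemma (2.2) gives
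$$\mathcal H_m(f_0)_0\cong R\Gamma\big(X_t\cap B,\mathcal H_m(f_t)\big)\cong\mathcal H_m(f_t)_0 .$$
Thus the family is equimultiple, which is the theorem of [BP].

**Example (4.2)** The complex $\mathcal H_1(f)$ is a shifted constant sheaf on $X\setminus\Sigma(f)$, extended by zero, where $\Sigma(f)$ is the set of critical points of $f$ in $X$.

Consider any family with $(0,dt)\notin W_F$. Lemma (2.2) computes the cohomology of $(X_t\cap B,\Sigma(f_t)\cap B)$, and shows that it vanishes if $0\in\Sigma(f_0)$. As $X_t\cap B$ is acyclic, so is $\Sigma(f_t)\cap B$. For isolated singularities this is the non-splitting theorem of Gabrielov, Lazzeri and Lê [Le]. Here the critical set may have any dimension.

The next example shows the range of the theorems of the second section.

**Example (4.3)** Let $f=x^{15}+y^{10}+z^6$ and $g_t=xy+tz$. It is shown in [BG] that the weighted homogeneous family $f^2-g_t^{12}$ is topologically right trivial and that its top Lê number jumps. Sums of copies of it in disjoint variables have the same properties, with singular sets of any dimension. Theorem (2.5) applies to them, although they are neither Whitney equisingular nor of constant Lê numbers.

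The curves $f=g_t=0$, due to Henry, form a topologically trivial family whose multiplicity drops from $12$ to $10$. So Theorem (2.3) fails in codimension two.

The threefold $x^2+y^2+z^2+w^3=0$ is a topological manifold [Bri]. The constant family therefore has a non-embedded trivialization which moves the singular point to a smooth one. So the condition on strata cannot simply be dropped from Theorem (2.3).

**Example (4.4)** Let $f$ have a $D(q,p)$ singularity,
$$f=\sum_{i\le j\le p}x_{ij}y_iy_j+y_{p+1}^2+\dots+y_c^2 .$$
The fixed cycles are $X$, the singular set $V=\{y=0\}$, and the locus $D\subset V$ where the quadratic form in $y$ degenerates. The Euler obstruction of $D$ is $0$ at points of even corank and $1$ at points of odd corank [BG, Example 3.4].

By (A), $\operatorname{Eu}(X,\cdot)$ is a combination of the constant function on $X$, $\operatorname{Eu}(V,\cdot)$ and $\operatorname{Eu}(D,\cdot)$. Theorem (3.1) then says that on $V$ the zeta function depends only on the parity of the corank.

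This can be checked directly. The blowup of $V$ is a log resolution. Its fibre $\mathbf P^{c-1}$ over a point of $V$ meets the strict transform of $X$ in a quadric, whose Euler characteristic is $c$ if the rank is even and $c-1$ if it is odd.
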